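\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qi}{Q_{\rm in}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Failure of weak soliton resolution in dimension three]{Failure of weak soliton resolution for the cubic Schr\"odinger equation with a potential in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the focusing cubic Schr\"odinger equation on $\RR^3$, with a smooth compactly supported potential, has global radial solutions, bounded in $H^1$, which are not the sum of a free wave and a spatially localized term. The weak form of soliton resolution proved by Tao in dimensions $n\geq 5$ is therefore false in dimension three when a potential is allowed. One can take any radial potential such that $-\Delta+V$ is nonnegative and has a zero resonance. The data are smooth, compactly supported and small in $\dot H^{1/2}$. Nearly all the mass is never radiated, and yet the kinetic energy of the non-radiated part tends to zero in time average. The proof combines a change of unknown, which turns the potential into the volume element of a manifold with a cylindrical end, with a rigidity theorem for invariant measures and a connectedness argument.
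\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are interested in the large time behaviour of radial solutions of
\begin{equation}\label{general}
i\partial_t u+\Delta u-Vu=\mathcal N(u),\qquad u(0)=u_0\in H^1(\RR^n),
\end{equation}
where $V$ is real, radial, smooth and compactly supported, and $\mathcal N$ is a mass-supercritical and energy-subcritical power nonlinearity. The soliton resolution conjecture predicts that a generic global solution, bounded in $H^1$, splits into a free wave and solitons. Its weak form concerns all such solutions and requires no knowledge of the solitons. It states that for some $u_+\in H^1$,
\begin{equation}\label{WSR}
u(t)=e^{it\Delta}u_++v(t),\qquad \{v(t),\ t\geq0\}\text{ relatively compact in }H^1.
\end{equation}
For $n\geq5$, \eqref{WSR} is a theorem of Tao \cite{Ta07}, who deduced from it the ``petite conjecture'' of Soffer \cite{So06} in these dimensions. We refer to \cite{Ta08} for the equation with a potential, and to \cite{SoWu23} for general localized interactions. No spectral assumption on $-\Delta+V$ is needed in these works.

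Less is known in dimension three. For the focusing cubic equation with $V=0$, Tao \cite{Ta04} obtained a decomposition with an error that is small in $\dot H^1$ but possibly not in $L^2$. For general interactions, Liu and Soffer \cite{LiSo} proved that $v$ is \emph{weakly localized}: its mean radius grows at most like $t^{1/2}$. Both results leave room for a part of the mass that is neither radiated nor localized. This part is absent for small data when $0$ is neither an eigenvalue nor a resonance of $-\Delta+V$, under further hypotheses on the bound states (\cite{GuNaTs04}, \cite{Na17}). It can be produced by an interaction depending explicitly on time, as shown by Yafaev \cite{Ya84} and by Soffer and Wu \cite{SoWu22}. To our knowledge, it was not known whether it can occur for an autonomous equation such as \eqref{general}.

Our purpose is to show that it does, for the equation
\begin{equation}\label{NLS}
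i\partial_t u+\Delta u-Vu=-|u|^2u,\qquad u(0)=u_0\in H^1_{\rm rad}(\RR^3).
\end{equation}
Throughout the paper $r=|x|$, and $V\in C_0^\infty(\RR^3)$ is real and radial. After a scaling we may suppose that it is supported in $\{r\leq1\}$. Our only assumption is
\begin{equation}\label{H}\tag{H}
\Delta\varphi=V\varphi\ \text{ for some radial }\varphi>0\text{ such that }\varphi=1/r\text{ for }r\geq1.
\end{equation}
It means that $-\Delta+V$ is nonnegative and has a resonance at $0$. To get an example, choose any smooth positive radial $\varphi$ equal to $1/r$ for $r\geq1$, and let $V=\Delta\varphi/\varphi$. A radial well $\gamma V_0$, $V_0\leq0$, also satisfies \eqref{H} when $\gamma$ is the depth beyond which the first bound state appears.

We use the normalizations
\begin{gather*}
M(u)=\frac1{4\pi}\int|u|^2,\qquad Q(u)=\frac1{4\pi}\int\big(|\nabla u|^2+V|u|^2\big),\qquad P(u)=\frac1{4\pi}\int|u|^4,\\
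E=\frac12Q-\frac14P,\qquad M_*=2\pi\Big(\int\varphi^4\Big)^{-1}.
\end{gather*}
The mass $M$ and the energy $E$ are conserved. For $\eps>0$, let
$$
\Omega_\eps=\Big\{u\in H^1_{\rm rad}:\ M(u)\leq(1+\eps)M_*,\quad Q(u)\leq\eps^2,\quad E(u)\leq\eps^3/4\Big\}.
$$
Unless otherwise indicated, constants depend only on $V$. Our first statement defines the radiation.

\begin{prop}\label{prop.global}
Assume \eqref{H} and let $\eps$ be small. If $u_0\in\Omega_\eps$, the solution of \eqref{NLS} is global, stays in $\Omega_\eps$, and satisfies $\|\nabla u(t)\|_{L^2}^2\leq C\eps$. The weak $H^1$ limit $u_+$ of $e^{-it\Delta}u(t)$ as $t\to+\infty$ exists, and $v(t)=u(t)-e^{it\Delta}u_+$ satisfies
\begin{align*}
M(v(t))&\longrightarrow M_b(u_0):=M(u_0)-M(u_+),\\
E(v(t))&\longrightarrow E_b(u_0):=E(u_0)-\frac1{8\pi}\|\nabla u_+\|_{L^2}^2.
\end{align*}
The functions $M_b$ and $E_b$ are upper semicontinuous on $\Omega_\eps$ for the $H^1$ norm.
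\end{prop}

Our main result is the following.

\begin{theo}\label{theo.main}
Assume \eqref{H} and let $\eps$ be small. There exists a real radial $u_0\in C_0^\infty(\RR^3)\cap\Omega_\eps$ such that, with the preceding notation,
\begin{gather}
\label{mass}
M_*\leq\lim_{t\to+\infty}M(v(t))\leq(1+\eps)M_*,\\
\label{vanish}
\lim_{T\to+\infty}\frac1T\int_0^T\|\nabla v(t)\|_{L^2}^2\,dt=0.
\end{gather}
Furthermore, every $H^1$-continuous path in $\Omega_\eps$ joining a function of mass less than $M_*$ to a function of negative energy contains an initial datum for which \eqref{mass} and \eqref{vanish} hold.
\end{theo}

\begin{corol}\label{corol}
Let $u$ be given by Theorem \ref{theo.main}. There is no $\tilde u_+\in L^2$ such that
$$
\lim_{R\to\infty}\ \limsup_{t\to+\infty}\int_{|x|\geq R}\big|u(t)-e^{it\Delta}\tilde u_+\big|^2=0.
$$
In particular $u$ does not scatter, and \eqref{WSR} fails, even with $L^2$ in place of $H^1$.
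\end{corol}

\begin{remark}
The radiation is a small part of the solution, since $M(u_+)\leq\eps M_*$. By interpolation, $u(t)$ is of size $O(\eps^{1/4})$ in the scale-invariant space $\dot H^{1/2}$. By \eqref{vanish}, $v(t)$ tends to $0$ in $L^6$ outside a set of times of density zero. Hence moving solitons, or other translated profiles, cannot account for its mass either.
\end{remark}

The proof starts from the change of unknown of Banica and Duyckaerts \cite{BaDu07} (see also Pierfelice \cite{Pi08}). It conjugates the radial Laplacian of a rotationally symmetric manifold to a Euclidean operator $-\Delta+V$. In \cite{BaDu07} it is used to show that a large volume growth acts as a higher dimension and improves scattering, the main point being the absence of a zero resonance. We use it in the opposite direction. Under \eqref{H}, the function $w=u/\varphi$ solves a Schr\"odinger equation without potential on a manifold with a cylindrical end, and with a localized nonlinearity. The effective dimension is thus one. At large scales the equation formally becomes
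$$
i\partial_tw+\partial_r^2w=0\quad(r>0),\qquad \partial_rw=-\frac1{2M_*}|w|^2w\quad(r=0).
$$
This is the mass-critical equation with point nonlinearity (\cite{AdTe01}, \cite{HoLi20}), which has solitons of mass $M_*$ at every scale. We do not use this limit in the proofs, but it explains the value of $M_*$.

We do not construct $u$ by an ansatz. The sets $\{M_b<M_*\}$ and $\{E_b<0\}$ are open and disjoint, so by connectedness some solution belongs to neither. For this solution, a localized remainder would carry a nonnegative energy. This is excluded by the next theorem, in which $\Omega_\eps$ has the weak topology of $H^1$.

\begin{theo}\label{theo.rigid}
Assume \eqref{H} and let $\eps$ be small. Let $\mu$ be a Borel probability measure on $\Omega_\eps$, invariant under the flow of \eqref{NLS}. If $\mu$ is not the Dirac mass at $0$, then $\int E\,d\mu<0$.
\end{theo}

Theorem \ref{theo.rigid} comes from a virial identity. Because the limit equation is mass-critical, the leading terms cancel, and one has to find the sign of the remainder. For this we view the equation as a differential equation in $r$ with values in $L^2(\mu)$. It shows that the average of $|w(r)|^4$ decreases on an interval of length $c/\eps$ and is almost nonincreasing afterwards. This gives a term of the right sign, larger than the others by a factor $\log(1/\eps)$.

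Let us state the limits of these results. The potential is essential to our argument, and the validity of \eqref{WSR} for $V=0$ and $n=3$ remains open. Theorem \ref{theo.main} shows that a proof would have to use the absence of a potential. We say nothing about $n=4$. Finally, we do not know the rate at which $v$ spreads, nor whether the time average in \eqref{vanish} can be removed.

In \S\ref{sub.general} we perform the change of unknown. Proposition \ref{prop.global} is proved in \S\ref{sub.bounds} and \S\ref{sub.radiation}. In \S\ref{sub.main} we deduce Theorem \ref{theo.main} and Corollary \ref{corol} from Theorem \ref{theo.rigid}, whose proof occupies Section \ref{sec.rigid}.

\section{Spreading solutions of NLS}

\subsection{General approach}\label{sub.general}
We use the standard $H^1$ theory of \eqref{NLS}: local well-posedness, uniqueness in $L^\infty_tH^1$, conservation laws and persistence of $H^2$ regularity (see \cite[Chapters 4 and 5]{Ca03}). We also use the compactness of the embedding $H^1_{\rm rad}\subset L^4$ (\cite{St77}), which makes $P$ weakly continuous on bounded sets. Primes denote derivatives in $r$. Let
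$$
\psi=r\varphi,\qquad\rho=\psi^2,\qquad K=\varphi^2,\qquad w=\frac u\varphi,\qquad y=ru=\psi w.
$$
Then $\psi''=V\psi$, and $\psi$ is comparable to $r$ on $(0,1]$. For $r\geq1$ we have $\psi=\rho=1$, $K=r^{-2}$ and $y=w$. Equation \eqref{NLS} is equivalent to each of
\begin{gather}
\label{eqw}
i\partial_tw+\rho^{-1}(\rho w')'=-K|w|^2w,\\
\label{eqy}
i\partial_ty+y''-Vy=-j,\qquad j:=r^{-2}|y|^2y,\qquad y|_{r=0}=0.
\end{gather}
The operator in \eqref{eqw} is the radial Laplacian of the metric $dr^2+\varphi(0)^{-2}\psi(r)^2d\omega^2$. We have
$$
M=\int_0^\infty\rho|w|^2,\qquad Q=\int_0^\infty\rho|w'|^2,\qquad P=\int_0^\infty\rho K|w|^4,\qquad \kappa:=\int_0^\infty\rho K=\frac1{2M_*}.
$$
The formula for $Q$ follows from an integration by parts for $u\in C_0^\infty$, and by density in general.

Let $\Qi=\int_0^1\rho|w'|^2$. The one-dimensional inequality on $[1,\infty)$ and the Sobolev inequality on the unit ball of $\RR^3$ give
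\begin{gather}
\label{sup}
\sup_{r\geq1}|w(r)|^2\leq2(MQ)^{1/2},\\
\label{sob}
\int_0^1\rho\,|w-w(1)|^p\leq C\Qi^{p/2},\qquad1\leq p\leq6.
\end{gather}
In particular
\begin{equation}\label{sob4}
\int_0^1\rho\,\big||w|^4-|w(1)|^4\big|\leq C\big(|w(1)|^3\Qi^{1/2}+\Qi^2\big).
\end{equation}

We call a real function $a(r)$ \emph{admissible} if the vector field $a(r)x/r$ is smooth on $\RR^3$ and $a'$ has compact support.

\begin{lemma}\label{lem.virial}
Let $a$ be admissible, $d=(\rho a)'/\rho$ and $Z_a(u)=\im\int_0^\infty\rho a\,\overline ww'$. For any $H^1$ solution, $\frac d{dt}Z_a(u(t))=D_a(u(t))$, where
\begin{equation}\label{virial}
D_a(u)=2\int_0^\infty\rho a'|w'|^2+\frac12\int_0^\infty\rho d'\,(|w|^2)'-\frac12\int_0^\infty\rho(Kd-aK')|w|^4.
\end{equation}
The functions $Z_a$ and $D_a$ are bounded on bounded subsets of $H^1_{\rm rad}$, and the last two terms of \eqref{virial} are weakly continuous on these sets.
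\end{lemma}
\begin{proof}
For an $H^2$ solution, \eqref{eqw} gives
$$
\frac d{dt}Z_a=-\re\int_0^\infty\big((\rho\overline w')'+\rho K|w|^2\overline w\big)(2aw'+dw),
$$
and \eqref{virial} follows by integration by parts. The general case is obtained by approximation. The function $d$ is smooth on $\RR^3$ with compact support. After one more integration by parts, the second term of \eqref{virial} is thus the integral of $|u|^2$ against a bounded function with compact support. Since $|Kd-aK'|\leq C_aK$, the third is the integral of $|u|^4$ against a bounded function.
\end{proof}

If $\mu$ is an invariant probability measure on a bounded subset of $H^1_{\rm rad}$, integrating the identity of Lemma \ref{lem.virial} over $t\in[0,1]$ and against $\mu$ yields
\begin{equation}\label{meanvirial}
\int D_a\,d\mu=0.
\end{equation}
We fix a smooth function $\chi$, $0\leq\chi\leq1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and write $\chi_R(r)=\chi(r/R)$.

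\subsection{Global in time bounds}\label{sub.bounds}
The energy of the limit equation is not coercive at mass $M_*$. Coercivity is restored by the tail $K=r^{-2}$, which produces a logarithm.

\begin{lemma}\label{lem.GN}
There exists $Q_0>0$ such that if $\delta\geq0$, $M(u)\leq(1+\delta)M_*$ and $Q(u)\leq Q_0$, then
$$
E(u)\geq Q(u)^{3/2}-\frac\delta2Q(u).
$$
\end{lemma}
\begin{proof}
It is enough to treat $\delta=0$. Indeed, this case applied to $(1+\delta)^{-1/2}u$ gives $P/4\leq(1+\delta)Q/2-Q^{3/2}$. We may assume $Q>0$. Let
$$
W=|w|,\qquad\alpha=W(1),\qquad\lambda=(M_*/Q)^{1/2},\qquad G=\int_1^\infty(W'+W/\lambda)^2.
$$
Expanding the square and using $M/\lambda^2\leq Q$, we get $G\leq2Q-\Qi-\alpha^2/\lambda$. Thus
$$
\Theta:=2Q-\alpha^2/\lambda\geq\Qi+G,\qquad0\leq\Theta\leq2Q.
$$
As $\kappa\lambda^2Q=1/2$,
\begin{equation}\label{GN1}
\frac\kappa4\alpha^4=\frac Q2\Big(1-\frac\Theta{2Q}\Big)^2\leq\frac Q2-\frac\Theta4.
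\end{equation}
By \eqref{sup}, $W^2\leq CQ^{1/2}$ on $[1,\infty)$. If $Q_0$ is small, \eqref{sob4} then gives
$$
\int_0^1\rho K(W^4-\alpha^4)\leq\frac12\Qi+CQ^{3/2}.
$$
On $[1,\infty)$, an integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\int_1^\infty\frac{W^4-\alpha^4}{r^2}&=4\int_1^\infty\frac{W^3}r\Big(W'+\frac W\lambda\Big)-\frac4\lambda\int_1^\infty\frac{W^4}r\\
&\leq\frac12G+CQ^{3/2}-\frac4\lambda\int_1^\infty\frac{W^4}r.
\end{align*}
Combining these two bounds with \eqref{GN1},
$$
E\geq\frac\Theta8+\frac1\lambda\int_1^\infty\frac{W^4}r-CQ^{3/2}.
$$
If $\Theta\geq Q$, the lemma follows for small $Q_0$. Otherwise $\alpha^2\geq\lambda Q$. Since $|W(r)-\alpha|^2\leq(r-1)Q$, we have $W\geq\alpha/2$ on $[1,1+\lambda/4]$, and
$$
\frac1\lambda\int_1^\infty\frac{W^4}r\geq\frac{M_*^{1/2}}{16}\,Q^{3/2}\log(1+\lambda/4).
$$
The conclusion follows again, because $\lambda$ is large when $Q_0$ is small.
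\end{proof}

From now on $\eps^2<Q_0$. By \eqref{sup} and \eqref{sob}, the elements of $\Omega_\eps$ satisfy
\begin{equation}\label{small}
\sup_{r\geq1}|w(r)|^2\leq C\eps,\qquad\Qi\leq\eps^2,\qquad\|\nabla u\|_{L^2}^2\leq4\pi Q+\int|V||u|^2\leq C\eps.
\end{equation}
If $M\leq(1+\eps)M_*$ and $Q=\eps^2$, Lemma \ref{lem.GN} gives $E\geq\eps^3/2$. By conservation of $M$ and $E$, a solution starting in $\Omega_\eps$ never reaches $Q=\eps^2$. It is therefore global and stays in $\Omega_\eps$. We denote the flow by $S_t$.

The functions $M$, $Q$ and $E$ are weakly lower semicontinuous, so $\Omega_\eps$ is compact and metrizable for the weak topology. The map $(t,u_0)\mapsto S_tu_0$ is continuous for this topology. To see this, take $u_{0,k}\rightharpoonup u_0$ in $\Omega_\eps$. The corresponding solutions are bounded in $L^\infty_tH^1\cap W_t^{1,\infty}H^{-1}$, so a subsequence converges weakly in $H^1$, locally uniformly in time. The limit solves \eqref{NLS} by the compact embedding in $L^4$, and it equals $S_tu_0$ by uniqueness.

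\subsection{The radiation}\label{sub.radiation}
We complete the proof of Proposition \ref{prop.global}, defining $u_+$ as in \cite{Ta04}. The function $Vu-|u|^2u$ is bounded in $L^1(\RR^3)$, uniformly on $\Omega_\eps$. By the dispersive estimate, for any Schwartz function $h$,
$$
\Big|\frac d{dt}\big(e^{-it\Delta}u(t),h\big)_{L^2}\Big|\leq Ct^{-3/2}\|h\|_{L^1}.
$$
Hence $u_+$ exists, and $(u_+,h)_{L^2}$ is a uniform limit of continuous functions of $u_0$. The map $u_0\mapsto u_+$ is thus continuous with values in the weak topology of $H^1$. It follows that $M(u_+)$ and $\|\nabla u_+\|_{L^2}$ are lower semicontinuous, so that $M_b$ and $E_b$ are upper semicontinuous.

As $t\to+\infty$,
\begin{equation}\label{freedecay}
e^{it\Delta}u_+\longrightarrow0\quad\text{in }L^4\text{ and in }H^1_{\rm loc},
\end{equation}
by the dispersive estimate and density. Moreover $e^{-it\Delta}v(t)\rightharpoonup0$, so $v(t)$ and $e^{it\Delta}u_+$ are asymptotically orthogonal in $L^2$ and in $\dot H^1$. This gives the limits of $M(v(t))$ and $E(v(t))$, and Proposition \ref{prop.global} is proved.

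We next show that the kinetic energy of $v$, unlike its mass, cannot escape to infinity. For $V=0$ a statement of this type is proved in \cite{Ta04}. We use the incoming/outgoing decomposition that goes back to Enss \cite{En78}.

\begin{lemma}\label{lem.ext}
Let $u_0\in\Omega_\eps$ and $Y=rv$. Then
$$
\lim_{R\to\infty}\ \limsup_{t\to+\infty}\int_R^\infty|Y'(t,r)|^2\,dr=0.
$$
\end{lemma}
\begin{proof}
Extend $Y$ and $G=Vy-j$ to odd functions of $x\in\RR$. Then $i\partial_tY+\partial_x^2Y=G$, and $e^{-it\partial_x^2}Y(t)\rightharpoonup0$ in $H^1(\RR)$. Uniformly in time,
\begin{equation}\label{Gbounds}
\|G\|_{L^2}\leq C,\qquad\big\|\partial_x\big((1-\chi(2x/L))G\big)\big\|_{L^2}\leq CL^{-2}\quad(L\geq2).
\end{equation}
The first bound follows from $H^1(\RR^3)\subset L^6$. The second holds because $G=-x^{-2}|y|^2y$ for $x\geq1$, and $y$ is bounded in $H^1(\RR)$.

Let $\eta\in(0,1)$, and let $\Pi_\pm$ be the Fourier multiplier with symbol $1-\chi(\pm\xi/\eta)$. Then
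\begin{equation}\label{low}
\|\partial_x(1-\Pi_+-\Pi_-)Y\|_{L^2}\leq C\eta.
\end{equation}

\noindent\emph{Step 1: a propagation estimate.} Let $\tau>0$, $R\geq4$ and $L=(R+\eta\tau)/2$. We claim that if $h$ is supported in $(-\infty,L]$, then
\begin{equation}\label{prop}
\big\|\partial_x\Pi_\pm e^{\mp i\tau\partial_x^2}h\big\|_{L^2(x>R)}\leq C_\eta L^{-2}\|h\|_{L^2}.
\end{equation}
Up to a constant and a complex conjugation, the kernel of the operator is
$$
k(x-x_1)=\int e^{i\Phi(\xi)}\xi\,(1-\chi(\xi/\eta))\,d\xi,\qquad\Phi(\xi)=(x-x_1)\xi+\tau\xi^2.
$$
For $x>R$ and $x_1\leq L$, we have $X:=x-x_1+\eta\tau\geq L$. For $\xi\geq\eta$, we have $\partial_\xi\Phi\geq X+\tau\xi$, and thus $|\partial_\xi^m(1/\partial_\xi\Phi)|\leq C_mX^{-1}\xi^{-m}$. Three integrations by parts give $|k|\leq C_\eta X^{-3}$, and Young's inequality gives \eqref{prop}.

Writing $G=\chi(2x/L)G+(1-\chi(2x/L))G$ and using \eqref{Gbounds}, we deduce that for all $s$,
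\begin{equation}\label{propG}
\big\|\partial_x\Pi_\pm e^{\mp i\tau\partial_x^2}G(s)\big\|_{L^2(x>R)}\leq C_\eta(R+\eta\tau)^{-2}.
\end{equation}

\noindent\emph{Step 2: Duhamel's formula.} We have
$$
Y(t)=i\int_t^\infty e^{i(t-s)\partial_x^2}G(s)\,ds=e^{it\partial_x^2}Y(0)-i\int_0^te^{i(t-s)\partial_x^2}G(s)\,ds,
$$
where the first integral converges weakly. Apply $\partial_x\Pi_+$ to the first expression and $\partial_x\Pi_-$ to the second. By \eqref{propG}, both integrals are then bounded by $C_\eta/R$ in $L^2(x>R)$. The term $\partial_x\Pi_-e^{it\partial_x^2}Y(0)$ tends to $0$ in $L^2(x>R)$, by \eqref{prop} and the density of $C_0^\infty$ in $H^1$. With \eqref{low}, we get
$$
\limsup_{t\to+\infty}\|\partial_xY(t)\|_{L^2(x>R)}\leq C\eta+C_\eta/R.
$$
Let $R\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{Proof of the main theorem}\label{sub.main}
In this subsection we assume Theorem \ref{theo.rigid}.

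\begin{prop}\label{prop.Eb}
For all $u_0\in\Omega_\eps$, $E_b(u_0)\leq0$. If $E_b(u_0)=0$, then \eqref{vanish} holds.
\end{prop}
\begin{proof}
Let $\mu_T=\frac1T\int_0^T\delta_{u(t)}\,dt$, and let $\mu$ be the limit of $\mu_{T_k}$ along a sequence $T_k\to+\infty$. Such limits exist because $\Omega_\eps$ is compact. They are invariant because the flow is continuous (this is the Krylov--Bogolyubov argument). We will prove
\begin{equation}\label{EbE}
E_b(u_0)\leq\int E\,d\mu.
\end{equation}

For $R\geq1$ let $Q_R(u)=\int_0^\infty\rho\chi_R|w'|^2$ and $a(r)=\int_0^r\chi_R$, which is admissible. By Lemma \ref{lem.virial}, $D_a-2Q_R$ is weakly continuous. As $Z_a$ is bounded, $\int D_a\,d\mu_T\to0$. Together with \eqref{meanvirial}, this gives
$$
\lim_{k\to\infty}\int Q_R\,d\mu_{T_k}=\int Q_R\,d\mu\leq\int Q\,d\mu.
$$
Now $Q(v)\leq Q_R(v)+\int_R^\infty|Y'|^2$. By \eqref{freedecay}, $Q_R(v(t))-Q_R(u(t))$ and $P(v(t))-P(u(t))$ tend to $0$. Letting $R\to\infty$ and using Lemma \ref{lem.ext}, we obtain
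$$
\limsup_{k\to\infty}\frac1{T_k}\int_0^{T_k}Q(v)\,dt\leq\int Q\,d\mu,\qquad\lim_{k\to\infty}\frac1{T_k}\int_0^{T_k}P(v)\,dt=\int P\,d\mu.
$$
Since $E(v(t))\to E_b(u_0)$, \eqref{EbE} follows.

By Theorem \ref{theo.rigid} we get $E_b(u_0)\leq0$. If $E_b(u_0)=0$, every limit $\mu$ is $\delta_0$, so $\mu_T\to\delta_0$. The time averages of $P(u)$ and $\int|V||u|^2$ then tend to $0$. By \eqref{freedecay} the same holds for $v$. Finally
$$
\|\nabla v\|_{L^2}^2=8\pi E(v)+2\pi P(v)-\int V|v|^2,
$$
which gives \eqref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.main}]
By Proposition \ref{prop.global}, the sets
$$
\mathcal O_1=\{M_b<M_*\},\qquad\mathcal O_2=\{E_b<0\}
$$
are open in $\Omega_\eps$ for the $H^1$ norm. They are disjoint. Indeed, if $u_0\in\mathcal O_1$, then for large $t$ we have $M(v(t))\leq M_*$ and $Q(v(t))\leq\eps^2+o(1)\leq Q_0$, so $E(v(t))\geq0$ by Lemma \ref{lem.GN}.

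As $M_b\leq M$ and $E_b\leq E$, a path as in the theorem starts in $\mathcal O_1$ and ends in $\mathcal O_2$. Being connected, it contains a point $u_0$ which is in neither set. Then $M_*\leq M_b(u_0)\leq(1+\eps)M_*$, which is \eqref{mass}. Moreover $E_b(u_0)\geq0$, so Proposition \ref{prop.Eb} yields \eqref{vanish}.

It remains to find such a path in $C_0^\infty$. If $M_*<\beta^2/2<(1+\eps)M_*$, the function $h(r)=\beta e^{-r}$ satisfies
\begin{equation}\label{profile}
\int_0^\infty h^2<(1+\eps)M_*,\qquad\kappa\,h(0)^4>2\int_0^\infty h'^2.
\end{equation}
By density in $H^1(0,\infty)$, \eqref{profile} also holds for some real smooth $h$, compactly supported in $[0,\infty)$ and constant near $0$. Let $u_\lambda=\lambda^{-1/2}\varphi(r)h(r/\lambda)$, which belongs to $C_0^\infty(\RR^3)$. As $\lambda\to\infty$,
$$
M(u_\lambda)\to\int_0^\infty h^2,\qquad\lambda^2Q(u_\lambda)\to\int_0^\infty h'^2,\qquad\lambda^2P(u_\lambda)\to\kappa\,h(0)^4.
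$$
For large $\lambda$ we thus have $M(u_\lambda)\leq(1+\eps)M_*$, $Q(u_\lambda)\leq\eps^3/2$ and $E(u_\lambda)<0$. The segment $\{su_\lambda,\ 0\leq s\leq1\}$ lies in $\Omega_\eps$ and has the required endpoints.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol}]
Assume that $\tilde u_+$ exists. Since free waves tend to $0$ in $L^2_{\rm loc}$, the scalar product of $u(t)-e^{it\Delta}\tilde u_+$ with any free wave tends to $0$. Thus $\tilde u_+=u_+$. By \eqref{mass}, there is then $R$ such that $\int_{|x|\leq R}|v(t)|^2\geq2\pi M_*$ for all large $t$. This integral is at most $CR^2\|\nabla v(t)\|_{L^2}^2$ by Sobolev's inequality, which contradicts \eqref{vanish}.
\end{proof}

\section{Invariant measures with small kinetic energy}\label{sec.rigid}

We now prove Theorem \ref{theo.rigid}. We fix $\mu$ and write $\av f=\int f\,d\mu$. The norm and the scalar product of $\HH=L^2(\Omega_\eps,\mu)$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$. No constant depends on $\eps$ or on $\mu$.

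\subsection{Known inequalities for the generator of the flow}
The operators $U_th=h\circ S_t$ form a strongly continuous unitary group on $\HH$, and they preserve all the $L^p(\mu)$ norms. By Stone's theorem, $U_t=e^{itB}$ with $B$ self-adjoint. The first inequality below is a weak form of the Stroock--Varopoulos inequality (see \cite{Va85}).

\begin{lemma}\label{lem.markov}
Let $h$ be in the domain of $|B|^{1/2}$, with $|h|^2\leq\delta$ almost everywhere. Then
\begin{gather}
\label{SV}
\re\big(|h|^{p-2}h,|B|^{1/2}h\big)\geq0,\qquad p=4,6,\\
\label{chain}
\big\||B|^{1/2}(|h|^2h)\big\|\leq3\delta\,\big\||B|^{1/2}h\big\|.
\end{gather}
\end{lemma}
\begin{proof}
By the spectral theorem, there are constants $c,c'>0$ such that
$$
|B|^{1/2}h=c\lim_{\eta\to0}\int_{|t|>\eta}\frac{h-U_th}{|t|^{3/2}}\,dt,\qquad\big\||B|^{1/2}h\big\|^2=c'\int_\RR\frac{\|h-U_th\|^2}{t^2}\,dt,
$$
and the finiteness of the last integral characterizes the domain. H\"older's inequality gives $\re(|h|^{p-2}h,h-U_th)\geq0$, hence \eqref{SV}. The map $z\mapsto|z|^2z$ is $3\delta$-Lipschitz on $\{|z|^2\leq\delta\}$, hence \eqref{chain}.
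\end{proof}

\subsection{Resolvent estimates}
For each $r>0$, we regard $y(r)$, $w(r)$ and $j(r)$ as functions of $u\in\Omega_\eps$, and thus as elements of $\HH$. As $\Omega_\eps$ is bounded in $H^1$, we have $y\in H^1_0((0,\infty);\HH)$. We also have
$$
J:=\int_0^\infty\|j(r)\|\,dr<\infty,
$$
by $H^1\subset L^6$ for $r\leq1$, and by \eqref{small} for $r\geq1$.

Let $\theta\in C_0^\infty(0,\infty)$. Equation \eqref{eqy} shows that $\int y\theta\,dr$ is in the domain of $B$, with
$$
B\int y\theta\,dr=\int(y\theta''-Vy\theta+j\theta)\,dr.
$$
Hence, if $\Pi$ is the spectral projector of $B$ on a bounded Borel set, then $\Pi y\in C^1([0,\infty);\HH)$ and
\begin{equation}\label{ODE}
(\Pi y)''=(B+V)\Pi y-\Pi j,\qquad\Pi y(0)=0.
\end{equation}
Let $z=\psi w'=y'-(\psi'/\psi)y$. Since $\psi''=V\psi$, \eqref{ODE} implies
\begin{equation}\label{flux}
\psi(r)\,\Pi z(r)=\int_0^r\psi\,(B\Pi y-\Pi j).
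\end{equation}
Because of the resonance, $y$ itself is not controlled by $J$. The following quantities are.

\begin{prop}\label{prop.res}
For all $r>0$, $y(r)$ is in the domain of $|B|^{1/2}$, and $\||B|^{1/2}y(r)\|\leq CJ$. For almost all $r>0$, $\|z(r)\|\leq CJ$. For almost all $r\geq1$,
\begin{equation}\label{outgoing}
g(r):=w'(r)+|B|^{1/2}w(r)\quad\text{satisfies}\quad\|g(r)\|\leq\sqrt2\int_r^\infty\|j\|.
\end{equation}
\end{prop}
\begin{proof}
It is enough to prove these bounds for $\Pi y$, with constants independent of $\Pi$. We omit $\Pi$ from the notation and treat $B$ as a bounded operator. Let $\Lambda=\Lambda(B)$, where $\Lambda(\omega)=\sqrt\omega$ for $\omega\geq0$ and $\Lambda(\omega)=i\sqrt{|\omega|}$ for $\omega<0$. Then $\Lambda^2=B$ and $\|e^{-s\Lambda}\|\leq1$ for $s\geq0$. With $\tilde\jmath=j-Vy$, \eqref{ODE} reads
$$
(y'\pm\Lambda y)'=\pm\Lambda(y'\pm\Lambda y)-\tilde\jmath.
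$$
As $y'+\Lambda y$ is square integrable, it tends to $0$ along some sequence $r_k\to\infty$. Therefore, for $0\leq r_0\leq r$,
\begin{align}
\label{plus}
(y'+\Lambda y)(r)&=\int_r^\infty e^{-(s-r)\Lambda}\tilde\jmath(s)\,ds,\\
\label{minus}
(y'-\Lambda y)(r)&=e^{-(r-r_0)\Lambda}(y'-\Lambda y)(r_0)-\int_{r_0}^re^{-(r-s)\Lambda}\tilde\jmath(s)\,ds.
\end{align}
Formula \eqref{plus} also holds with $\Lambda^*$ in place of $\Lambda$. For $r\geq1$ we have $\tilde\jmath=j$, $y=w$ and
$$
g=\frac{1-i}2(y'+\Lambda y)+\frac{1+i}2(y'+\Lambda^*y),
$$
which proves \eqref{outgoing}. For the other two bounds, we split the spectrum at $|\omega|=\omega_0$, where $\omega_0$ is large and depends only on $V$.

\medskip
\noindent\emph{Step 1: the part $|\omega|>\omega_0$.} As $y(0)=0$, \eqref{plus} bounds $y'(0)$. Using \eqref{plus}, and \eqref{minus} with $r_0=0$, we get
$$
\sup_r\big(\|y'\|+\|\Lambda y\|\big)\leq C\int_0^\infty\|\tilde\jmath\|\leq CJ+C\omega_0^{-1/2}\sup_r\|\Lambda y\|.
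$$
The last term is finite, and we choose $\omega_0$ so that it is absorbed. The bound on $z$ follows from $|\psi'/\psi|\leq C/r$ and $\|y(r)\|\leq r\sup\|y'\|$.

\medskip
\noindent\emph{Step 2: the part $|\omega|\leq\omega_0$.} Let $y_\omega$ be the real solution of $y_\omega''=(\omega+V)y_\omega$ with $y_\omega(0)=0$ and $y_\omega'(0)=1$. Let $z_\omega=\psi\,(y_\omega/\psi)'$. Then
\begin{equation}\label{zomega}
\psi(r)z_\omega(r)=\omega\int_0^r\psi y_\omega,
\end{equation}
so that $|z_\omega|\leq C|\omega|$ on $(0,1]$. We claim that
\begin{equation}\label{jost}
\big|y_\omega'(1)+\Lambda(\omega)y_\omega(1)\big|\geq c|\omega|^{1/2},\qquad|\omega|\leq\omega_0.
\end{equation}
If $\omega<0$, the square of the left-hand side is $y_\omega'(1)^2+|\omega|y_\omega(1)^2$, and $y_\omega'(1)^2+y_\omega(1)^2$ is bounded from below by compactness. If $\omega\geq0$, \eqref{zomega} shows that $y_\omega/\psi$ is positive and nondecreasing. Its limit at $0$ is $1/\varphi(0)$. Thus $y_\omega(1)\geq1/\varphi(0)$ and $y_\omega'(1)=z_\omega(1)\geq0$. This proves \eqref{jost}.

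Let $y_B(r)$ and $z_B(r)$ be the corresponding functions of $B$. By \eqref{ODE} and Gronwall's lemma, on $[0,1]$,
$$
y(r)=y_B(r)\,y'(0)+e(r),\qquad e(0)=0,\qquad\|e'(r)\|\leq CJ.
$$
Inserting this in \eqref{plus} at $r=1$ and using \eqref{jost}, we get $\|\Lambda y'(0)\|\leq CJ$. It follows that $\|\Lambda y\|\leq CJ$ on $[0,1]$. It also follows that
$$
\|z\|\leq\|z_B\,y'(0)\|+CJ\leq C\|By'(0)\|+CJ\leq CJ\qquad\text{on }(0,1].
$$
For $r\geq1$ we have $z=y'$ and $\tilde\jmath=j$. The two bounds extend to this region by \eqref{plus}, and \eqref{minus} with $r_0=1$.
\end{proof}

In particular, since $\Qi=\int_0^1|z|^2$,
\begin{equation}\label{Qin}
\av\Qi\leq CJ^2.
\end{equation}

\subsection{Decay of the fourth moment}
Let
$$
F(r)=|w(r)|^2w(r),\qquad\sigma(r)=\|F(r)\|,\qquad A=\sigma(1)^2,\qquad q(r)=\av{|w(r)|^4}.
$$
Note that $\psi j=\rho KF$. On $[1,\infty)$, the functions $q$ and $\sigma^2$ are bounded and locally absolutely continuous, with
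\begin{equation}\label{deriv}
q'=4\re(F,w'),\qquad(\sigma^2)'=6\re(|w|^4w,w').
\end{equation}
We have $|F(r)-F(1)|\leq C|w(1)|^2|w(r)-w(1)|+C|w(r)-w(1)|^3$. By \eqref{sob}, \eqref{small} and \eqref{Qin},
\begin{equation}\label{Fin}
\int_0^1\rho\,\|F(r)-F(1)\|^2\,dr\leq C\av{\eps^2\Qi+\Qi^3}\leq C\eps^2J^2.
\end{equation}
For $r\geq1$, \eqref{small} and the bound $\|w'\|\leq CJ$ give
\begin{equation}\label{Fout}
\|F(r)-F(1)\|\leq C\eps\|w(r)-w(1)\|\leq C\eps rJ.
\end{equation}

\begin{lemma}[Estimate for all $r\geq1$]\label{lem.far}
If $\eps$ is small, then $J^2\leq CA$, and $q'(r)\leq CAr^{-1/2}$ for almost all $r\geq1$.
\end{lemma}
\begin{proof}
Substitute $w'=g-|B|^{1/2}w$ in \eqref{deriv}. By \eqref{SV} and \eqref{small},
\begin{equation}\label{mono}
q'\leq4\sigma\|g\|,\qquad(\sigma^2)'\leq C\eps\,\sigma\|g\|.
\end{equation}
Let $N=\sup_{r\geq1}r^{-1/4}\sigma(r)$, which is finite. As $\|j\|=r^{-2}\sigma$ for $r\geq1$, \eqref{outgoing} gives $\|g(r)\|\leq2Nr^{-3/4}$. The second inequality of \eqref{mono} then yields
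$$
\sigma(r)\leq\sigma(1)+C\eps\int_1^r\|g\|\leq\sigma(1)+C\eps Nr^{1/4}.
$$
Hence $N\leq2\sigma(1)$ if $\eps$ is small. The first inequality of \eqref{mono} now gives the bound on $q'$.

We also get $\int_1^\infty\|j\|\leq C\sigma(1)$. On $(0,1]$ we have $j=r\varphi^3F$, so that by the Cauchy--Schwarz inequality and \eqref{Fin},
$$
\int_0^1\|j\|\leq C\Big(\int_0^1\rho\|F\|^2\Big)^{1/2}\leq C\sigma(1)+C\eps J.
$$
Thus $J\leq C\sigma(1)$ if $\eps$ is small.
\end{proof}

\begin{lemma}[Estimate for intermediate $r$]\label{lem.near}
There exist $c_0,c_1>0$ such that, if $\eps$ is small, $q'(r)\leq-c_1A$ for almost all $r\in[1,c_0/\eps]$.
\end{lemma}
\begin{proof}
By \eqref{chain}, \eqref{small} and Proposition \ref{prop.res}, $\||B|^{1/2}F(1)\|\leq C\eps J$. Hence, for any $\Pi$ and any $s>0$,
$$
\big|(F(1),B\Pi y(s))\big|\leq C\eps J^2.
$$
Take the scalar product of \eqref{flux} with $F(1)$, and let $\Pi$ increase to the identity. For almost all $r\geq1$, we obtain
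$$
\re(F(1),w'(r))\leq-\int_0^r\rho K\,\re(F(1),F(s))\,ds+C\eps rJ^2.
$$
By \eqref{Fin} and \eqref{Fout}, replacing $F(s)$ with $F(1)$ in the integral produces an error of at most $C\eps rJ\sigma(1)$. By \eqref{Fout} again, replacing $F(1)$ with $F(r)$ on the left produces an error of at most $C\eps rJ^2$. Since $J^2\leq CA$,
$$
q'(r)\leq-4A\int_0^1\rho K+C\eps rA,
$$
and the lemma follows.
\end{proof}

\subsection{Proof of the rigidity theorem}
Let $a=\rho^{-1}\int_0^r\rho$. The vector field $a(r)x/r$ is smooth, and $(\rho a)'=\rho$. For $r\geq1$ we have $a(r)=a(1)+r-1$, which is comparable to $r$.

We apply \eqref{meanvirial} to the admissible function $a\chi_R$, for which $d=\chi_R+a\chi_R'$ and $|d'|\leq C/R$. The second term of \eqref{virial} is then $O(1/R)$, uniformly on $\Omega_\eps$. In the other two we let $R\to\infty$ by dominated convergence. This gives
$$
\Big\langle2\int_0^\infty\rho a'|w'|^2-\frac12\int_0^\infty\rho(K-aK')|w|^4\Big\rangle=0.
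$$
We subtract $4E=2\int\rho|w'|^2-\int\rho K|w|^4$. The function $\rho(K+aK')=(\rho aK)'$ has integral zero, because $\rho aK$ vanishes at $0$ and at infinity. Therefore
\begin{equation}\label{final}
-4\av E=2\int_0^1\rho(a'-1)\av{|w'|^2}+\frac12\int_0^\infty(\rho aK)'\,\big(q(r)-q(1)\big)\,dr.
\end{equation}

By \eqref{Qin} and Lemma \ref{lem.far}, the first term on the right is at least $-CA$. On $(0,1]$ we have $|(\rho aK)'|\leq C\rho$. By \eqref{sob4}, the contribution of this interval to the second term is at least
$$
-C\av{|w(1)|^3\Qi^{1/2}+\Qi^2}\geq-C\big(A^{1/2}J+J^2\big)\geq-CA.
$$
On $[1,\infty)$ we have $\rho aK=a/r^2$, and we integrate by parts. The boundary terms vanish because $q$ is bounded. By Lemmas \ref{lem.far} and \ref{lem.near}, this part equals
$$
-\frac12\int_1^\infty\frac a{r^2}\,q'(r)\,dr\geq cA\int_1^{c_0/\eps}\frac{dr}r-CA\int_{c_0/\eps}^\infty\frac{dr}{r^{3/2}}.
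$$
Returning to \eqref{final}, we conclude that
$$
-4\av E\geq\big(c\log(1/\eps)-C\big)A\geq A
$$
if $\eps$ is small. Thus $\av E<0$ unless $A=0$. If $A=0$, then $J=0$ by Lemma \ref{lem.far}. This means that $u=0$ almost surely, that is $\mu=\delta_0$. Theorem \ref{theo.rigid} is proved. \qed

\end{document}
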